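\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,times,hyperref}
\def\al{\alpha}\def\de{\delta}\def\ga{\gamma}\def\ka{\kappa}\def\la{\lambda}
\def\Om{\Omega}\def\om{\omega}\def\pa{\partial}\def\ep{\epsilon}
\def\X{\mathcal X}\def\Y{\mathcal Y}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title{Critical Phenomena in the Gravitational Collapse of Non-Isentropic Gaseous Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the supersonic self-similar implosions of the Euler--Poisson system, found by Alexander, Had\v zi\'c and Schrecker for $\ga\in(\frac{19}{12},\frac{11}6)$, are critical solutions. We consider all smooth radial data with a gravitationally bound centre at which the pressure vanishes to fourth order, as it does for these implosions. No smallness is assumed. One explicit number $d$ determines the fate of the core. If $d>0$ it converges to Penston's pressure-free collapse, if $d=0$ it converges to the supersonic implosion, and if $d<0$ shocks form before it can collapse. We construct a smooth solution connecting the two self-similar flows and prove universal scaling laws at the threshold, with mass exponent $3(3\ga-4)/(11-6\ga)$. All three behaviours occur for compactly supported stars.
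\end{abstract}

\tableofcontents

\section{Introduction}

An ideal gas moving under its own Newtonian gravity obeys the non-isentropic Euler--Poisson system
\begin{equation}\label{E:EP}
\begin{aligned}
\pa_t\varrho+\nabla\cdot(\varrho\boldsymbol u)&=0,&\qquad
\varrho(\pa_t+\boldsymbol u\cdot\nabla)\boldsymbol u+\nabla P+\varrho\nabla\varphi&=0,\\
(\pa_t+\boldsymbol u\cdot\nabla)(P\varrho^{-\ga})&=0,&
\Delta\varphi&=4\pi\varrho.
\end{aligned}
\end{equation}
Here $\varrho$, $\boldsymbol u$, $P$ and $\varphi$ are the density, velocity, pressure and potential, and $\ga$ is the adiabatic exponent. We study spherically symmetric flows and write $u$ for the radial velocity.

The physics literature assigns two roles to self-similar collapsing solutions. Some are attractors, such as the isothermal solution of Larson and Penston \cite{Larson,Penston}. Others are \emph{critical}: they attract a hypersurface of data which separates two different outcomes, and nearby solutions obey universal power laws. This was discovered numerically in general relativity by Choptuik \cite{Choptuik} and explained in terms of a single growing mode in \cite{KHA}; see the survey \cite{GHM}. For the isothermal Newtonian gas, the numerical work \cite{MH,HMS} identifies one of Hunter's solutions \cite{Hunter} as critical.

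On the rigorous side, self-similar collapsing stars with constant entropy and $1\le\ga<\frac43$ were constructed in \cite{GHJLP,GHJS22,Sandine}, dust-like collapse in \cite{GHJDust}, and collapsing white dwarfs in \cite{ChenLin}. The Larson--Penston solution is stable under small radial perturbations \cite{GHJS25}. Without gravity, the isentropic implosions of \cite{MRRS} are unstable to shock formation \cite{CRS}, while Chen, Shkoller and Vicol \cite{CSV} constructed implosions with zero central pressure and analysed their stability under small perturbations. Scaling laws at the threshold of extremal black holes, which is not self-similar, are proved in \cite{AKU}.

Alexander, Had\v zi\'c and Schrecker \cite{AHS} showed that variable entropy permits smooth self-similar collapse for $\ga\in(\frac{19}{12},\frac{11}6)$, a range containing the monatomic value $\frac53$. We call their solution the \emph{supersonic collapse}. It has infinite mass, and its pressure vanishes like $r^4$ at the centre. Its role in the dynamics was left open. We determine that role among all radial data with the same order of vanishing, a class which is preserved by the flow.

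\begin{theorem}[Main Theorem: Informal statement]
Let $\ga\in(\frac{19}{12},\frac{11}6)$. Consider smooth radial data whose centre is gravitationally bound and whose pressure vanishes there to fourth order. The data whose core converges to the supersonic collapse form an explicit hypersurface. On one side of it the core converges to Penston's pressure-free collapse, and on the other side shocks form first. Near the hypersurface, both outcomes obey universal scaling laws.
\end{theorem}

We know of no earlier proof of such a picture for a self-gravitating gas. The threshold here separates smooth collapse from shock formation, rather than from dispersion. We do not treat non-radial data, other orders of vanishing, or the continuation of the flow past a shock.

\subsection{Scaling Symmetries}

Throughout, $\ga\in(\frac{19}{12},\frac{11}6)$ is fixed and
\[
m=3\ga-4\in\big(\tfrac34,\tfrac32\big),\qquad \mu=\tfrac m3,\qquad \de=3-2m=11-6\ga,\qquad \sigma=2\mu-\tfrac12\in\big(0,\tfrac12\big).
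\]

\begin{definition}
A smooth radial datum at $t=0$, defined near the origin of $\mathbb R^3$, is \emph{admissible} if $\varrho>0$, if $P=P_4r^4+O(r^6)$ with $P_4>0$, and if $\pa_ru(0)<\sqrt{8\pi\varrho(0)/3}$.
\end{definition}

The last condition says that the centre does not expand at the escape rate or faster. Label the shell enclosing the mass $M=\frac29a^3$ by $a$, write its radius as $r=a\,\xi(t,a)$, and put $x=\log a$, $D=\pa_x$. Then
\[
\varrho=\frac1{6\pi J},\qquad P=\frac{\ka(a)a^4}{27\pi J^\ga},\qquad J=\xi^2(\xi+D\xi),
\]
where $\ka$ is positive and independent of time. The functions $\ka$, $\xi(0,\cdot)$ and $\xi_t(0,\cdot)$ are smooth and even. System \eqref{E:EP} becomes
\begin{equation}\label{E:L}
\xi_{tt}+\tfrac29\xi^{-2}+\tfrac29a^2\xi^2(D+4)(\ka J^{-\ga})=0.
\end{equation}
Let $\tau=T-t$, where $T$ will be the collapse time of the centre. For $\tau_0,b>0$, equation \eqref{E:L} is invariant under
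\begin{equation}\label{E:Scaling}
\xi\mapsto\tau_0^{-2/3}\xi(\tau_0\tau,ba),\qquad \ka\mapsto b^2\tau_0^{-2\mu}\ka(ba).
\end{equation}
We use the case $\tau_0=1$ to normalise admissible data by $\ka(0)=1$. The possible asymptotic states belong to the following family.

\begin{lemma}[The model solutions]\label{L:Series}
There is a unique power series $F=\sum F_{ij}y_1^iy_2^j$ with $F_{00}=1$ and $F_{01}=\frac23$ such that, for all $k\ge0$ and $d\in\mathbb R$,
\[
\Xi_{k,d}(\tau,a)=\tau^{2/3}F(y_1,y_2),\qquad y_1=ka^2\tau^{-2\mu},\quad y_2=da^2\tau^{-1},
\]
solves \eqref{E:L} with $\ka\equiv k$. It converges near $y=0$, and $F_{10}=\frac4{(m+1)\de}$.
\end{lemma}

\begin{proof}
Let $\mathcal E=2\mu y_1\pa_{y_1}+y_2\pa_{y_2}$ and $F=1+f$. With $D=2y\cdot\nabla_y$, the equation reads
\[
(\mathcal E-1)(\mathcal E+\tfrac23)f=-\tfrac29(F^{-2}-1+2f)-\tfrac29y_1F^2(D+4)\big(F^3+F^2DF\big)^{-\ga}.
\]
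The right side contains neither the monomial $1$ nor $y_2$. Since $\frac12<2\mu<1$, the operator on the left multiplies every other monomial $y_1^iy_2^j$ by a number of modulus at least $C^{-1}(1+i+j)^2$. This gives uniqueness and the value of $F_{10}$. The norms $\|f\|_l=\sum(1+i+j)^l|f_{ij}|R^{i+j}$ are algebra norms. For small $\|f\|_2$, the right side has size $O(R+\|f\|_2^2)$ and Lipschitz constant $O(R+\|f\|_2)$ as a map from $\|\cdot\|_2$ to $\|\cdot\|_0$. For small $R$, the contraction principle therefore applies in a ball $\|f\|_2\le CR$.
\end{proof}

By uniqueness, $\Xi_{0,d}=(\tau+da^2)^{2/3}$. For $d>0$ this is Penston's self-similar pressure-free collapse \cite{Penston}. The solution of \cite{AHS} is self-similar, even and analytic, and has $P\varrho^{-\ga}\propto M^{4/3}$ and central density $(6\pi\tau^2)^{-1}$. After normalisation it is therefore $\Xi_{1,0}$. For $d\ne0$, the scaling \eqref{E:Scaling} takes $\Xi_{1,d}$ to $\Xi_{1,\pm1}$ when $(\tau_0,b)$ equals
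\begin{equation}\label{E:Star}
\tau_*=|d|^{3/\de},\qquad a_*=|d|^{m/\de}.
\end{equation}

\subsection{A Selection Principle}

The coefficients of the formal expansion $\xi\sim\sum_j\xi_j(t)a^{2j}$ satisfy a triangular system of ordinary differential equations, beginning with
\[
\ddot\xi_0=-\tfrac29\xi_0^{-2},\qquad \mathcal L\xi_1=-\tfrac89\xi_0^{2-3\ga},\qquad\text{where }\ \mathcal L=\pa_t^2-\tfrac49\xi_0^{-3}.
\]
The quantity $\dot\xi_0^2-\frac49\xi_0^{-1}$ is constant. For admissible data it follows that $\xi_0$ vanishes at a finite time $T$, near which $\xi_0=\tau^{2/3}g(\tau^{2/3})$ with $g$ analytic and $g(0)=1$. The equation for each further $\xi_j$ is linear, so all coefficients exist on $[0,T)$.

We have $\mathcal L\dot\xi_0=0$. Let $\psi$ be the second solution of $\mathcal L\psi=0$, given near $T$ by $\psi=-\dot\xi_0\int_t^T\dot\xi_0^{-2}\sim\frac9{10}\tau^{4/3}$. We define
\begin{equation}\label{E:d}
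d=\lim_{t\to T}(\psi\dot\xi_1-\dot\psi\xi_1)=(\psi\dot\xi_1-\dot\psi\xi_1)\big|_{t=0}-\frac89\int_0^T\psi\,\xi_0^{2-3\ga}\,dt.
\end{equation}
The integrand is $O(\tau^{-2\mu})$, hence integrable. The number $d$ is a non-constant affine function of $(\xi_1,\dot\xi_1)(0)$, with coefficients depending smoothly on $(\xi_0,\dot\xi_0)(0)$. Thus $\{d=0\}$ is a smooth hypersurface. For the model $\Xi_{1,d}$, formula \eqref{E:d} returns the parameter $d$.

\begin{remark}[A monatomic star at rest]
Let $\ga=\frac53$, $u=0$ and $\varrho=\varrho_c(1-\varrho_2r^2+\dots)$. Then $\mathcal L(\xi_1-2)=0$, $\dot\psi<0$ and $\xi_1(0)=4\pi\varrho_c^2\varrho_2/(15P_4)$. So $d$ has the sign of $2\pi\varrho_c^2\varrho_2-15P_4$.
\end{remark}

\subsection{Main Theorems and Methodology}

By \emph{the solution} we mean the classical solution in the domain of determinacy of the data. A \emph{shock forms} at a point with $a>0$ if, on approach to it, $\pa_ru$ is unbounded below while $\varrho$, $\varrho^{-1}$, $u$ and $P$ stay bounded. We compare two flows by the relative errors in the radius, velocity and density of each shell:
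\[
\dist(\xi,\bar\xi)=|\xi/\bar\xi-1|+|\xi_t/\bar\xi_t-1|+|J/\bar J-1|.
\]

\begin{theorem}[The connecting solution]\label{T:Connect}
For $d\ge0$, the model $\Xi_{1,d}$ extends to a smooth solution on $\{\tau\ge0,\ a\ge0\}\setminus\{(0,0)\}$. For $d>0$,
\[
\lim_{\tau+a\to\infty}\dist(\Xi_{1,d},\Xi_{1,0})=0,\qquad \lim_{\tau+a\to0}\dist(\Xi_{1,d},\Xi_{0,d})=0.
\]
\end{theorem}

\begin{theorem}[Classification]\label{T:Main}
Take any admissible datum and define $d$ by \eqref{E:d}.
\begin{enumerate}
\item[(i)] If $d\ge0$, there are $a_0,C>0$ such that the solution is smooth on $[0,T]\times[0,a_0]\setminus\{(T,0)\}$ and satisfies there
\begin{equation}\label{E:Conv}
\dist(\xi,\Xi_{1,d})\le C(\tau+a^2)^\sigma.
\end{equation}
For $d=0$ it thus converges to the supersonic collapse, and $\varrho(T,r)\sim C_\ga r^{-6/(3\ga-2)}$ as $r\to0$. For $d>0$ it converges to Penston's collapse, and $\varrho(T,r)\sim\frac1{14\pi}d^{-6/7}r^{-12/7}$.
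\item[(ii)] If $d<0$, then for every small $b>0$ a shock forms at a point with $b\le a\le2b$ and $\tau\asymp|d|b^2$. In particular, the solution is not smooth on $[0,T)\times[0,a_0]$ for any $a_0>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Scaling laws]\label{T:Scaling}
Fix an admissible datum with $d=0$. There are $a_0>0$ and a $C^\infty$-neighbourhood of this datum among admissible data in which the following hold uniformly.
\begin{enumerate}
\item[(i)] For $d\ge0$, Theorem \ref{T:Main}(i) holds with fixed $a_0$ and $C$. For $d>0$,
\[
\varrho(T,r)=(1+o(1))\,d^{-6/\de}\varrho_+\big(r\,d^{-(3\ga-2)/\de}\big)\qquad\text{as }r\to0,
\]
where $\varrho_+$ is the final density of $\Xi_{1,1}$. Hence the two power laws of Theorem \ref{T:Main}(i) meet at the edge of a core of mass $\asymp d^{3(3\ga-4)/(11-6\ga)}$.
\item[(ii)] For $d<0$, the first singularity in $\{a\le a_0\}$ is a shock. It forms on a shell enclosing a mass $\asymp|d|^{3(3\ga-4)/(11-6\ga)}$, at a time $t_s$ which satisfies, as $d\to0$,
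\[
T-t_s\sim\tau_-|d|^{3/(11-6\ga)},\qquad \varrho(t_s,0)\sim(6\pi\tau_-^2)^{-1}|d|^{-6/(11-6\ga)}.
\]
The constant $\tau_-\in(0,\infty)$ depends only on $\ga$.
\end{enumerate}
\end{theorem}

These theorems concern the core, and a general star may develop unrelated shocks further out. The next statement provides stars which do not.

\begin{corollary}[Isolated stars]\label{C:Stars}
There is a smooth, compactly supported admissible datum with $d=0$ with the following property. For this datum, and for all small admissible perturbations supported in a fixed ball inside the star, the solution on $\mathbb R^3$ has no singularity in $\{a\ge a_0,\ t\le T\}$. In particular, each of the three behaviours is the first singularity of a star of finite mass and energy.
\end{corollary}

\begin{remark}[The band structure]
The homogeneous solution $\dot\xi_0$ at order $a^{2j}$ contributes $a^{2j}\tau^{-1}=\tau^{2j\mu-1}y_1^j$ to $\tau^{-2/3}\xi$. At fixed $y_1$ this grows exactly when $\ga<\frac43+\frac1{2j}$. These values are the endpoints of the bands observed in \cite{AHS}, and $(\frac{19}{12},\frac{11}6)$ is the band with exactly one growing mode.
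\end{remark}

Section \ref{S:Local} treats a shrinking region around the centre. Sound can only leave this region, so a singular weight reduces the problem to finitely many Taylor coefficients. Taylor coefficients at a point of zero pressure also govern the stability theory in \cite{CSV}.

The main step is the global existence of $\Xi_{1,d}$ in Section \ref{S:Global}, where there is no small parameter. Scaling and time translation give two solutions of the linearised equation. Their quotient $h$ measures the failure of self-similarity, and we show that it is monotone along both families of characteristics. Along incoming characteristics the flow then follows the self-similar ordinary differential equation with a forcing of one sign. We confine it to an invariant region, in the spirit of the bootstrap bounds of \cite{AHS}, and a further barrier excludes shocks.

Section \ref{S:Shock} treats $d<0$. There the pressure-free caustic moves supersonically, which is incompatible with smooth compression of the gas. We use the Riccati equations of Lax \cite{Lax}, with corrections for variable entropy and geometry as in \cite{CYZ}.

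\section{Local Existence}\label{S:Local}

We introduce the quantities
\begin{gather*}
V=-\xi_t/\xi,\qquad \beta=D\xi/\xi,\qquad q=1+\beta,\qquad n=4+D\log\ka,\qquad \al=\tfrac{\ga+1}4,\\
G=\tfrac29\xi^{-3},\qquad \Pi=\tfrac29\ka a^2\xi^{1-3\ga}q^{-\ga},\qquad c=\sqrt{\ga\Pi/q},\qquad \pa_\pm=\pa_t\pm cD,\qquad B_\pm=\pa_\pm\beta.
\end{gather*}
Thus $J=\xi^3q$, and $\pa_+$, $\pa_-$ differentiate along outgoing and incoming characteristics. Set
\[
U[\xi]=(\tau^{-2/3}\xi,\ \tau V,\ \beta,\ \tau B_+,\ \tau B_-),\qquad \la=\tau^{-2\mu}+|d|\tau^{-1},\qquad \zeta=a^2\la.
\]
The vector $U$ is invariant under \eqref{E:Scaling}. From now on, all constants attached to an admissible datum are uniform in a $C^\infty$-neighbourhood of it.

\begin{theorem}[Local existence]\label{T:Local}
For every admissible datum there are $\eta,C>0$ such that the solution exists and is smooth on $\{0\le t<T,\ \zeta\le\eta\}$, and satisfies $|U[\xi]-U[\Xi_{1,d}]|\le C\tau^\sigma$ there.
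\end{theorem}

\subsection{Characteristic Form}

\begin{lemma}
Smooth solutions of \eqref{E:L} satisfy the diagonal system
\begin{equation}\label{E:Diag}
\begin{gathered}
\xi_t=-V\xi,\qquad \beta_t=\tfrac12(B_++B_-),\qquad V_t=V^2+G+\Pi(n-3\ga\beta)-\tfrac c2(B_+-B_-),\\
\pa_\mp B_\pm=V(B_++B_-)+S+\Big(H_\pm-\frac\al qB_\pm\Big)(B_\pm-B_\mp),
\end{gathered}
\end{equation}
where
\begin{align*}
S&=3G\beta-\Pi\big[(n-2-(3\ga-1)\beta)(n-3\ga\beta)+Dn\big],\\
H_\pm&=\tfrac{3\ga-1}4V\pm\tfrac c4\big(3n+4-(9\ga-7)\beta\big).
\end{align*}
Moreover, with $Y_\pm=q^{-\al}B_\pm$,
\begin{align}
\pa_\pm V&=V^2+G+\Pi(n-3\ga\beta)\mp cB_\pm,\label{E:V}\\
\pa_\mp Y_\pm&=-\al q^{\al-1}Y_\pm^2+(V+H_\pm)Y_\pm+q^{-\al}S+(V-H_\pm)q^{-\al}\pa_\mp q.\label{E:Lax}
\end{align}
\end{lemma}

\begin{proof}
Dividing \eqref{E:L} by $\xi$ gives $V_t=V^2+G+\Pi(n-3\ga\beta)-c^2D\beta$. Since $DV=-\beta_t$, this yields \eqref{E:V}. Applying $D$ to it gives
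\[
\beta_{tt}-D(c^2D\beta)=2V\beta_t+S+c^2(n-3\ga\beta+3q)D\beta.
\]
Hence $\pa_\mp B_\pm=2V\beta_t+S\pm\big[\pa_\pm\log c\pm c(n-3\ga\beta+3q)\big]cD\beta$. Now insert $\pm2cD\beta=B_\pm-B_\mp$ and
\begin{equation}\label{E:c}
\pa_\pm\log c=\tfrac{3\ga-1}2V\pm\tfrac c2\big(n-2-(3\ga-1)\beta\big)-\tfrac{2\al}qB_\pm.
\end{equation}
Finally, \eqref{E:Lax} follows from $\pa_\mp q=B_\mp$.
\end{proof}

Equation \eqref{E:L} is strictly hyperbolic where $a,\ka>0$. By the standard theory \cite[Chapter IV]{Hormander}, smooth solutions are unique in domains of determinacy. They continue as long as $(\xi,V,\beta,B_\pm)$ stays in a compact subset of $\{\xi>0,\ q>0\}$. The coefficients of \eqref{E:Diag} are smooth in $(a\sqrt\ka,n,Dn)$, including at $a\sqrt\ka=0$.

We shall use the following elementary comparison. If $U$ solves a diagonal system $\pa_sU_i+c_i(U)DU_i=f_i(U)$ and $\bar U$ solves it up to an error $\mathrm{Err}$, then, in the maximum norm,
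\begin{equation}\label{E:Comp}
\big|(\pa_s+c_i(U)D)(U_i-\bar U_i)\big|\le C_0|U-\bar U|+|\mathrm{Err}|.
\end{equation}
Here $C_0$ depends only on $\sup|D\bar U|$ and on the Lipschitz constants of $c_i$ and $f_i$ in $U$.

\subsection{Estimates on Taylor Coefficients}

Write $\Xi_{1,d}=\sum_j\Xi^{(j)}(\tau)a^{2j}$, so that $\Xi^{(j)}=O(\tau^{2/3}\la^j)$.

\begin{lemma}\label{L:Jets}
For $j\ge0$ and $0\le i\le2$ we have $|(\tau\pa_\tau)^i(\xi_j-\Xi^{(j)})|\le C_j\tau^{2/3+\sigma}\la^j$.
\end{lemma}

\begin{proof}
The case $j=0$ is clear. Suppose that $\mathcal Le=O(\tau^{-4/3-l})$. Variation of constants with the basis $\dot\xi_0=O(\tau^{-1/3})$, $\psi=O(\tau^{4/3})$ gives $(\tau\pa_\tau)^ie=O(\tau^{2/3-l})$ for $i\le2$ in each of two cases:
\[
\text{(a) }\ l>1;\qquad\qquad \text{(b) }\ -\tfrac23<l<1\ \text{ and }\ \psi\dot e-\dot\psi e\to0\ \text{ as }t\to T.
\]
By \eqref{E:d}, case (b) applies to $e=\xi_1+d\dot\xi_0-F_{10}\tau^{2/3-2\mu}$ with $l=2\mu-\frac23$. Since $-\dot\xi_0=\frac23\tau^{-1/3}(1+O(\tau^{2/3}))$, this settles $j=1$.

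For $j\ge2$, $\mathcal L\xi_j$ is a finite linear combination of terms
\[
\xi_0^{-2}\prod(\xi_i/\xi_0)\qquad\text{and}\qquad \ka^{(2j')}(0)\,\xi_0^{2-3\ga}\prod(\xi_i/\xi_0).
\]
The indices $i$ lie in $[1,j-1]$ and sum to $j$ and to $j-1-j'$ respectively. We have $\xi_0^{2-3\ga}\le C\tau^{-4/3}\la$, and terms with $j'\ge1$ gain a factor $\la^{-1}\le\tau^{2\mu}$. Subtracting the equation for $\Xi^{(j)}$ and using induction, we get
\[
|\mathcal L(\xi_j-\Xi^{(j)})|\le C\tau^{-4/3+\sigma}\big(\tau^{-2\mu j}+|d|^j\tau^{-j}\big).
\]
Since $4\mu-\sigma>1$, case (a) applies to both parts.
\end{proof}

\subsection{Proof of the Local Existence Theorem}

\begin{proof}[Proof of Theorem \ref{T:Local}]
In the time $s=-\log\tau$, system \eqref{E:Diag} becomes a diagonal system for $U$. Its coefficients are smooth functions of $U$, $a\tau^{-\mu}\sqrt\ka$, $n$ and $Dn$, and its speeds are $c_i=O(\sqrt\zeta)$. For large $N$, set
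\[
\bar\xi=\Xi_{1,d}+\sum_{j<N}(\xi_j-\Xi^{(j)})a^{2j},\qquad \bar U=U[\bar\xi].
\]
At each time, regard $\ka-1$ and $\tau^{-2/3}(\tau\pa_\tau)^i(\bar\xi-\Xi_{1,d})$, $i\le2$, as functions of the small variable $\sqrt\zeta$. By Lemma \ref{L:Jets} they are $O(\tau^\sigma)$ in every $C^l$. The same then holds for $\tau^{4/3}$ times the residual of $\bar\xi$ in \eqref{E:L}. This residual vanishes to order $2N$ at $a=0$. By Taylor's theorem, $\bar U$ solves the diagonal system with
\[
|\mathrm{Err}|\le C_N\varpi,\qquad \varpi=\tau^\sigma\zeta^N.
\]
Enlarging $C_N$, we also have $|U-\bar U|<C_N\varpi$ at $t=0$.

Next, $\bar U=U[\xi_0]+O_N(\zeta)$ and $D\bar U=O_N(\zeta)$, and $U[\xi_0]$ ranges over a compact subset of the state space. So for $\eta$ small depending on $N$, and as long as $|U-\bar U|$ is small, \eqref{E:Comp} holds with $C_0$ \emph{independent of $N$}. Choose $N$ with $N\mu\ge C_0+3$, and then $\eta$ so small that $2|c_i|\le\mu$. Then
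\[
(\pa_s+c_iD)\log\zeta\ge\mu,\qquad (\pa_s+c_iD)\varpi\ge(C_0+2)\varpi.
\]
Work on $\{\zeta\le\eta,\ x\ge x_1+s\}$, through whose sides all characteristics exit. At a first point where $|U_i-\bar U_i|=C_N\varpi$, inequality \eqref{E:Comp} would give $C_0+2\le C_0+1$. Hence $|U-\bar U|<C_N\varpi$ throughout. For small $\eta$ this keeps $|U-\bar U|$ small, so the solution continues. Letting $x_1\to-\infty$ gives existence for $a>0$ and the stated estimate.

The vector $(U,DU,\dots,D^lU)$ solves a diagonal system of the same type. The same argument shows that $D^l(U-\bar U)=O(a^{2N})$ as $a\to0$, locally uniformly in $t<T$, for every $l$ and all large $N$. Thus $\xi$ is smooth and even at $a=0$.
\end{proof}

\section{Global Existence}\label{S:Global}

\subsection{Existence of the Connecting Solution}

In this subsection $\ka\equiv k>0$, $d\ge0$ and $\xi=\Xi_{k,d}$. We describe the gas by the \emph{state} $(\beta,\ep,W)$, where $\ep=ka^2\xi^{-m}$ and $W=V^2/G$. When $V>0$, the following are functions of the state:
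\begin{gather*}
z=\frac\beta q,\qquad \om=2-m\beta,\qquad p=\frac\Pi G=\ep q^{-\ga},\qquad A=p(4-3\ga\beta),\qquad \tilde p=\frac p{1+A},\\
\theta=\frac{1+A}W,\qquad \nu=\theta-\frac12,\qquad v=\frac cV=\Big(\frac{\ga\tilde p\theta}q\Big)^{1/2},\qquad E=\frac32m\beta-\om\nu.
\end{gather*}
We also set
\begin{gather*}
\ep_1=\tfrac18(m+1)\de\le\tfrac{21}{64},\qquad \nu_1=\tfrac14m\de\le\tfrac9{32},\qquad \ell=\max\{m-1,0\},\qquad L=\tfrac43\ell,\\
h=\frac\om{3V}-\tau,\qquad \Psi=c\,(4\beta+3\beta^2)+L\beta\sqrt G.
\end{gather*}
We will propagate $\beta>0$ and $V>0$ together with the bootstrap bounds
\begin{gather}
\ep<\ep_1\beta q^{-\de/3},\qquad \nu<\nu_1z,\qquad W<2q,\label{E:B1}\\
h>0,\qquad \pa_+h>0>\pa_-h,\label{E:B2}\\
B_++\Psi>0.\label{E:B3}
\end{gather}
When $d=0$, \eqref{E:B2} is replaced by $h\equiv0$. In both cases $\om\ge3\tau V\ge0$. Let $\mathcal S$ be the set of states with $0<\beta\le2/m$ and $\ep,W>0$ which satisfy \eqref{E:B1} weakly. Define vector fields $\X$ and $\Y_\pm$ on the state space by
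\[
\X(\beta,\log\ep,\log W)=(E,\ m^2-\om^2v^2,\ 2m\nu-3\beta\om v^2),\qquad \Y_\pm(\beta,\log\ep,\log W)=(1,\ 0,\ \mp2v).
\]

\begin{lemma}
As long as $V>0$ and $|\om v|<m$, every function $f$ of the state satisfies
\begin{equation}\label{E:Control}
\pa_\pm f=\frac V{m\mp\om v}\big(\X f-3(\pa_\pm h)\Y_\pm f\big).
\end{equation}
Moreover, with $\phi_\pm=\pm\pa_\pm h$ and $Z=a^5\xi_t^2c$,
\begin{equation}\label{E:phi}
\pa_\mp\phi_\pm=\big(\pa_t\log c-\tfrac12\pa_\mp\log Z\big)\phi_\pm+\tfrac12(\pa_\pm\log Z)\phi_\mp.
\end{equation}
\end{lemma}

\begin{proof}
Equation \eqref{E:V} reads $\pa_\pm V=V^2(\frac32+\nu)\mp cB_\pm$. Therefore
\begin{gather*}
3\pa_\pm h=E-(m\mp\om v)B_\pm/V,\qquad \pa_\pm\log\ep=V(m\pm\om v),\\
\pa_\pm\log W=2\nu V\mp v(2B_\pm-3\beta V).
\end{gather*}
Eliminating $B_\pm$ gives \eqref{E:Control}. The linearisation of \eqref{E:L} has the form $a^5e_{tt}=D(a^5c^2De)+\mathcal Ve$ for some potential $\mathcal V$. Indeed, the variation of $J$ is $(D+3)(\xi^2e)$, so the pressure term contributes an operator that is symmetric for the measure $a^5dx$. By time translation and by \eqref{E:Scaling}, both $\xi_\tau$ and $\frac23\xi-\tau\xi_\tau-\mu D\xi=h\xi_\tau$ solve this linear equation. Hence $\pa_t(Zc^{-1}h_t)=D(ZcDh)$, which is \eqref{E:phi}.
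\end{proof}

\begin{lemma}\label{L:Bounds}
On $\mathcal S$ we have $z\le\frac2{m+2}<\frac8{11}$. The quantity $w=p/(z(1-z))$ satisfies $w\le\frac13$, and $8w\le2-2\ell-3\ell^2$ if $m>1$. Furthermore,
\[
1+A\ge\frac1q,\qquad \tilde p\le\frac3{19},\qquad v^2\le\frac{3\ga}{49}\theta<\frac1{12},\qquad E\ge(m^2+2\nu_1z)\beta.
\]
In particular $p\le\frac1{12}$, $\om^2v^2\le\frac23m^2$ and $W\ge1/q$.
\end{lemma}

\begin{proof}
By \eqref{E:B1}, $w\le\ep_1q^{(m-1)/3}$. This is less than $\frac13$ if $m\le1$. If $m>1$, then $q\le3$ and
\[
8w\le(2+\ell)(1-2\ell)(1+\tfrac\ell2)\le2-2\ell-3\ell^2.
\]
So $p\le\beta/(3q^2)$ in both cases. Since $(m+1)\beta\le\frac{14}3$,
\[
\frac{1+A}p=\frac1p+4-3\ga\beta\ge\frac3\beta+10-(m+1)\beta\ge\frac3\beta+\frac{16}3.
\]
As $\beta<\frac83$, this gives $\tilde p\le\frac3{19}$. It also gives $q/\tilde p\ge(1+\beta)(\frac3\beta+\frac{16}3)\ge\frac{49}3$. The function $1+A$ is affine in $p$ and is at least $1/q$ both at $p=0$ and at $p=\beta/(3q^2)$. Next, $\theta\le\frac12+\frac9{32}\cdot\frac8{11}=\frac{31}{44}$, whence $v^2\le\frac{31}{392}<\frac1{12}$. Finally, $E/\beta\ge\frac32m-2\nu_1(1-z)=m^2+2\nu_1z$.
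\end{proof}

\begin{lemma}\label{L:Inward}
At a point of $\mathcal S$ where one of the bounds \eqref{E:B1} is an equality, both $\X$ and $\Y_-$ point strictly to the side on which that bound holds.
\end{lemma}

\begin{proof}
The three bounds express the positivity of
\[
\Delta_1=\log\frac{\ep_1\beta q^{-\de/3}}\ep,\qquad \Delta_2=\log\frac{1+2\nu_1z}{2\theta},\qquad \Delta_3=\log\frac{2q}W.
\]
Clearly $\Y_-\Delta_1>0$. By Lemma \ref{L:Bounds},
\begin{equation}\label{E:D1}
\X\Delta_1=\Big(1-\frac\de3z\Big)\frac E\beta-m^2+\om^2v^2\ge\frac{m\de^2}6z(1-z).
\end{equation}
Also $\X\Delta_3\ge(m^2-2m\nu_1)z>0$. If $W=2q$, then $4q^2v^2=2\ga p<1$, so $\Y_-\Delta_3=\frac1q-2v>0$.

For $\Delta_2$, note that $\Y_-A=-\ga pq^{-1}(7-(m+1)\beta)<0$. Hence $\Y_-\Delta_2>0$. A direct calculation gives
\begin{equation}\label{E:D2}
\begin{gathered}
\X\Delta_2=\frac{2\nu_1E}{q^2(1+2\nu_1z)}+2m\nu-\tilde p\,\mathcal B,\\
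\mathcal B=(4-3\ga\beta)(m^2-\om^2v^2)+\ga z\Big(3\om\theta-\big(7-(m+1)\beta\big)\frac E\beta\Big).
\end{gathered}
\end{equation}
Suppose that $\nu=\nu_1z$. Since $\frac\de2(m^2-1)\le\frac16$, we have
\[
\frac E{\beta(1+2\nu)}\ge\frac{m^2+2\nu}{1+2\nu}\ge m^2-\frac{m\beta}6.
\]
The first two terms of $\X\Delta_2$ therefore sum to at least
\[
\frac{2m\nu_1\beta}{q^2}\Big(m+1+\frac56\beta\Big)\ge\frac{4m^2\ep_1\beta}{q^2}\Big(1+\frac\beta3\Big)>4m^2p.
\]
It remains to show that $\mathcal B\le4m^2(1+A)$.

If $3\ga\beta\le4$, then $A\ge0$, $\om\theta\le q$ and $7-(m+1)\beta\ge3q$. Hence
\[
\mathcal B\le4m^2+3\ga\beta(1-2m^2)\le4m^2.
\]
If $3\ga\beta>4$, the first term of $\mathcal B$ is at most $\frac13m^2(4-3\ga\beta)\le4m^2A$. In this case $q>\frac32>\de$, so $2\om\theta\le2-m\beta+m\de z\le2$. Since $\ga z\le\frac43$ and $m^2>\frac9{16}$, the second term is at most $\frac43\max\{3-\frac73m^2,0\}\le4m^2$.
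\end{proof}

\begin{lemma}\label{L:Initial}
All the bootstrap bounds hold when $y_1>0$, $y_2\ge0$ and $y_1+y_2$ is small.
\end{lemma}

\begin{proof}
By Lemma \ref{L:Series}, $\tau V=\frac23+O(|y|)$ and $\tau c\asymp\sqrt{y_1}$. Up to errors $O(|y|^2)$,
\[
\ep=y_1,\qquad \beta=\frac{y_1}{\ep_1}+\frac43y_2,\qquad W=2+\frac{\de y_1}{\ep_1},\qquad \nu=\frac{\nu_1y_1}{\ep_1}.
\]
This gives $\beta>0$, $W<2q$ and $B_+>0$. Next,
\[
h=(1-2\mu)\,da^2\,\frac{\pa_{y_2}F}{\frac23F-\mathcal EF},
\]
and the last factor is analytic and equals $1$ on $\{y_1=0\}$. For $d>0$ we obtain $h>0$, $Dh/h=2+O(y_1)$ and $\tau h_t/h=O(y_1)$. This proves \eqref{E:B2}.

The analytic functions $\ep_1\beta q^{-\de/3}-\ep$ and $\nu_1z-\nu$ increase with $y_2$ near the origin. So it suffices to prove that they are positive on $\{y_2=0\}$. There $h=0$, so by \eqref{E:Control} the states form an orbit of $\X$, with $\X\beta=m^2\beta+O(\beta^2)$. On this orbit write
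\[
\Delta_1=u_1\beta+O(\beta^2),\qquad \nu=\nu_1z-u_2\beta^2+O(\beta^3),\qquad \Delta_2=2u_2\beta^2+O(\beta^3).
\]
Compare with the state that has the same $\beta$ and $\Delta_1=\Delta_2=0$. For small $\beta$ that state lies in $\mathcal S$, so it satisfies the inequality \eqref{E:D1} and $\X\Delta_2>0$. In passing from it to the orbit, $\nu$, $E$ and $\tilde p$ change by $-u_2\beta^2$, $2u_2\beta^2$ and $-\ep_1u_1\beta^2$, up to $O(\beta^3)$. The quantities $v^2$ and $\mathcal B=4m^2+O(\beta)$ change by $O(\beta^2)$. The leading terms of the identities in \eqref{E:D1} and \eqref{E:D2} thus give
\[
m^2u_1\ge2u_2+\tfrac16m\de^2,\qquad 4m^2u_2\ge(4\nu_1-2m)u_2+4m^2\ep_1u_1.
\]
Consequently
\[
0<(4m^2+2m-4\nu_1-8\ep_1)u_2=(4m-3)(2m+1)u_2.
\]
Since $m>\frac34$, we conclude that $u_2>0$, and then $u_1>0$.
\end{proof}

The next two lemmas provide the signs needed to propagate \eqref{E:B2} and \eqref{E:B3}.

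\begin{lemma}\label{L:Z}
Let the state lie in $\mathcal S$ and $V>0$. For either sign, if $\pa_\pm h=0$ then $\pa_\pm\log Z>0$.
\end{lemma}

\begin{proof}
Up to a constant factor, $Z=a^{5-5/m}\ep^{(m+5)/(2m)}Wq^{-2\al}$. From \eqref{E:Control} and $E=1+m\beta-\om\theta$ we get
\begin{align*}
\frac{m\mp\om v}V\pa_\pm\log Z={}&\frac{m(m+3)}2-\frac{m+7}6\big(1+(m-1)z\big)\pm5(m-1)v\\
&+\theta\Big[2m+\frac\om q\Big(\frac{\ga+1}2-\ga\tilde p\big(6+\tfrac{1-m}2\beta\big)\Big)\Big].
\end{align*}
Since $6+\frac{1-m}2\beta\le\frac{19}3$ and $\tilde p\le\frac3{19}$, the square bracket is at least $2m-(\ga-1)\ge m$. Also
\[
5|m-1|v\le m\theta+\frac{75\ga}{196m}(m-1)^2\le m\theta+(m-1)^2.
\]
If $m\le1$, the first two terms sum to at least $\frac16(3m^2+8m-7)>\frac1{16}>(m-1)^2$. If $m>1$, they sum to at least $\frac13m(m+1)>\frac14>(m-1)^2$.
\end{proof}

\begin{lemma}\label{L:Barrier}
Let the state lie in $\mathcal S$, $V>0$ and $B_-\ge0$. If $B_++\Psi=0$, then $\pa_-(B_++\Psi)>0$.
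\end{lemma}

\begin{proof}
Put $\Phi=4\beta+3\beta^2$. By \eqref{E:Diag} and \eqref{E:c}, $\pa_-(B_++\Psi)=\mathcal C_1B_-+\mathcal C_0$, where
\begin{align*}
\mathcal C_1&=\tfrac{1-m}4V+c\big(\Phi'-\tfrac{3\al}q\Phi-4+\tfrac{3m+5}4\beta\big)+L\sqrt G\,(1-\al z),\\
\mathcal C_0&=S+c\Phi\big[\tfrac{m-1}4V-c(5-\tfrac{5m+11}4\beta)\big]-L\beta\sqrt G\big[\tfrac{m+1}4V+c(4-\tfrac{3m+11}4\beta)\big]-\tfrac\al q\Psi^2.
\end{align*}
Since $\Phi\le4\beta q$ and $12\al=m+7$,
\begin{equation}\label{E:C1}
\mathcal C_1\ge\tfrac{1-m}4(V+c\beta)+L\sqrt G\,(1-\al z).
\end{equation}
We have $c/\sqrt G=(1-z)\sqrt{\ga wz}$. Setting $\Lambda=c\Phi/(\beta\sqrt G)=(4-z)\sqrt{\ga wz}$, we find
\[
\frac{\mathcal C_0}{G\beta}=3-wQ+\frac{m-1}4\sqrt W\,\Lambda-L\Theta,
\]
where
\begin{align*}
Q&=\big(2-(5+m)z\big)\big(4-(8+m)z\big)+\ga z(4-z)\big(5-\tfrac{11m+65}{12}z-\al z^2\big),\\
\Theta&=\tfrac{m+1}4\sqrt W+\sqrt{\ga wz}\,\big(4-\tfrac{3m+27}4z\big)+\al z(L+2\Lambda).
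\end{align*}
The second term of $Q$ is at most $\ga z(4-z)(5-6z-\frac58z^2)\le\ga z(20-26z)$. Using $z\le\frac2{m+2}$, we obtain
\[
Q\le8-\frac{28-2m}3z+\frac{3m^2+13m+16}3z^2\le8-\frac z3\Big(14-8m-\frac{16}{11}\Big)\le8.
\]

\emph{Case $m\le1$.} Here $L=0$, so $\mathcal C_1\ge0$. We have $Q\le8-\frac32z$, $W\le\frac{22}3$ and $\ga w\le\frac59$. Therefore $\mathcal C_0/(G\beta)\ge\frac13+\frac z2-\frac35\sqrt z>0$.

\emph{Case $m>1$.} Here $z\le\frac23$, $W\le6$, $\al z\le\frac49$, $L\le\frac23$ and $\ga w\le\frac{5+\ell}3\cdot\frac{1-\ell}4\le\frac49$. Thus
\[
(V+c\beta)/\sqrt G\le\sqrt6+(\tfrac23)^{5/2}<\tfrac{80}{27},
\]
and \eqref{E:C1} gives $\mathcal C_1\ge0$. Moreover
\[
\Theta\le\tfrac58\sqrt6+\tfrac23\sqrt z\,(4-2z)+\tfrac8{27}<\tfrac{10}3,
\]
so $L\Theta\le5\ell$. Hence $\mathcal C_0/(G\beta)\ge3-8w-5\ell\ge1-3\ell+3\ell^2>0$.
\end{proof}

We solve the equation on the compact regions
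\begin{equation}\label{E:Lens}
\Om=\big\{0\le\tau\le\tau_2,\ |x|\le R+\tfrac14\log(1+\tau/\tau_1)\big\},\qquad R\ge1.
\end{equation}
Since $2\mu>\frac12$, the quantity $a^2(\tau^{-2\mu}+\tau^{-1})$ tends to zero on the base $\{\tau=\tau_2\}$ as $\tau_2\to\infty$.

\begin{theorem}\label{T:Global}
For $k>0$ and $d\ge0$, the model $\Xi_{k,d}$ extends smoothly to $\{\tau\ge0,\ a>0\}$ and satisfies the bootstrap bounds there. For each $R$ and all small $\tau_1$, the characteristics leave $\Om$ transversally through its sides.
\end{theorem}

\begin{proof}
\emph{Step 1: Consequences of the bootstrap bounds.} We have $1\le q\le\frac{11}3$ and $q^{-1}\le W\le2q$. The function $\xi$ decreases in time, and $\xi^{-m}\le C/(ka^2)$ because $\ep$ is bounded. Hence
\[
c\le V\le C(ka^2)^{-3/(2m)},\qquad \tau c\le\tfrac13\om v<\tfrac15.
\]
Fix $R$. For small $\tau_1$ these bounds give $c<\frac1{4(\tau+\tau_1)}$ on the sides of $\Om$: use the first when $\tau\le5\tau_1$ and the second otherwise. This is the transversality.

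By \eqref{E:Control}, \eqref{E:B2} and \eqref{E:B3},
\[
-\Psi\le B_+\le\frac{VE}{m-\om v},\qquad B_-\ge\frac{VE}{m+\om v}>0.
\]
Then \eqref{E:Diag} gives $\pa_+B_-\le C(1+B_-)$ on $\Om$, so $B_-$ is bounded as well. Thus the solution continues in $\Om$ as long as the bootstrap bounds hold.

\emph{Step 2: Propagation.} Choose $\tau_2$ so large that Lemma \ref{L:Initial} applies on the base. Suppose that some bound fails for the first time at a point of $\Om$. By Step 1 the solution is smooth there, with $V>0$ and $\beta>0$, and its state lies in $\mathcal S$.

Since $\pa_-h\le0$, identity \eqref{E:Control} and Lemma \ref{L:Inward} show that $\pa_-\Delta_i>0$ wherever $\Delta_i=0$. So \eqref{E:B1} cannot fail. By Lemma \ref{L:Barrier}, neither can \eqref{E:B3}.

If $d=0$, then $h\equiv0$ by uniqueness for the linear system \eqref{E:phi}. Let $d>0$, and suppose that $\phi_\pm=0$ at the point. By Lemma \ref{L:Z}, $\pa_\pm\log Z>0$ nearby. Then \eqref{E:phi} gives $\pa_\mp\phi_\pm\ge-C\phi_\pm$ just before the point, so $\phi_\pm$ cannot reach zero. Finally, $h$ increases along outgoing characteristics and stays positive.

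The solution therefore exists on all of $\Om$. As $R$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Convergence Away from the Centre}

We return to an admissible datum. For $b>0$, let $\xi^b$ be the image of the solution under \eqref{E:Scaling} with $\tau_0=\tau_b$, where
\[
\tau_b=b^{1/\mu}+|d|b^2,\qquad k_b=b^2\tau_b^{-2\mu},\qquad d_b=db^2/\tau_b.
\]
This scaling takes $\ka$ to $k_b\ka(b\,\cdot)$ and $\Xi_{1,d}$ to $\Xi_{k_b,d_b}$. The pair $(k_b,d_b)$ lies on the compact arc $\mathcal K=\{(k,d'):k\ge0,\ k^{1/(2\mu)}+|d'|=1\}$. For $d\ne0$ we have $|d_b|=\big(1+(b/a_*)^{\de/m}\big)^{-1}$.

\begin{lemma}\label{L:Cauchy}
Let $(\bar k,\bar d)\in\mathcal K$, and let $\Xi_{\bar k,\bar d}$ be smooth, with $\xi,q>0$, on a compact region $\Om'\subset\{a>0\}$. Suppose that $\pa\Om'$ consists of a segment of $\{\tau=\tau_2\}$ on which $a^2(\tau^{-2\mu}+\tau^{-1})\le\eta$, and of finitely many arcs through which all characteristics exit transversally. Then:
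\begin{enumerate}
\item[(i)] The models with parameters near $(\bar k,\bar d)$ exist on $\Om'$. Their vectors $(\xi,V,\beta,B_\pm)$ depend continuously on the parameters in $C^1(\Om')$.
\item[(ii)] If $(k_b,d_b)$ is near $(\bar k,\bar d)$ and $b$ is small, then $\xi^b$ exists on $\Om'$. Its vector differs from that of $\Xi_{k_b,d_b}$ by $O(b^{2\sigma})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply \eqref{E:Comp} and Gronwall's inequality to \eqref{E:Diag} together with its $x$-derivative. The coefficients and the data on the base depend continuously on the parameters, also at $k=0$, where the models are explicit.

For (ii), apply \eqref{E:Comp} with $\Xi_{k_b,d_b}$ as the reference. By (i), $C_0$ is uniform. The coefficients differ by $O(b^2)$. By Theorem \ref{T:Local}, the data on the base differ by $O(\tau_b^\sigma)=O(b^{2\sigma})$. In both parts, the resulting bounds allow continuation to all of $\Om'$.
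\end{proof}

\begin{proposition}\label{P:Outer}
There are $a_0,\varepsilon_0,C>0$ such that, if $0<b\le a_0$ and $d_b\ge-\varepsilon_0$, the solution is smooth near $\{0\le t\le T,\ a=b\}$ and satisfies \eqref{E:Conv} on this segment.
\end{proposition}

\begin{proof}
Every point of $\mathcal K$ with $\bar d\ge0$ satisfies the hypothesis of Lemma \ref{L:Cauchy} on a region \eqref{E:Lens}, on which also $V>0$. This follows from Theorem \ref{T:Global}, or from the explicit formula if $\bar k=0$. By compactness, finitely many such regions serve for all $d_b\ge-\varepsilon_0$. Lemma \ref{L:Cauchy} covers the part $\tau\le\tau_2\tau_b$ of the segment, and Theorem \ref{T:Local} covers the rest. The pieces agree on overlaps by uniqueness, because their backward characteristics remain in them until they enter $\{\zeta\le\eta\}$.
\end{proof}

\section{Shock Formation and Scaling Laws}\label{S:Shock}

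\subsection{Formation of Shocks}

\begin{proposition}\label{P:Shock}
There is $\varepsilon_1>0$ such that, if $d<0$ and $b,k_b\le\varepsilon_1$, then $\xi^b$ forms a shock at a point with $1\le a\le2$ and $2\le\tau\le10$.
\end{proposition}

\begin{proof}
For the limiting model $\Xi_{0,-1}=(\tau-a^2)^{2/3}$, the function $q$ vanishes on the curve $\tau=\frac73a^2$. On that curve $\xi=(\frac43a^2)^{2/3}$, $V=\frac12a^{-2}$ and $B_\pm=-\frac34a^{-2}$.

Fix a small $\vartheta>0$; the implied constants below do not depend on it. Apply Lemma \ref{L:Cauchy} to the part of \eqref{E:Lens} that precedes the curve on which this model has $q=\vartheta/2$. For small $\varepsilon_1$, the level set $\{q=\vartheta\}$ of $\xi^b$ over $1\le a\le2$ is a graph $\tau=\frac73a^2+O(\vartheta)$. On it,
\[
\tfrac{11}{10}\le\xi\le\tfrac72,\qquad |V|\le1,\qquad B_\pm\le-\tfrac16.
\]
For $1\le a\le2$ and $1\le\xi\le4$ we have $c^2\asymp k_bq^{-\ga-1}$. So there is $q_1\asymp k_b^{1/(\ga+1)}$, smaller than $\vartheta$, such that $c\le C$ when $q\ge q_1$ and $c\ge1$ when $q=q_1$.

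While $B_\pm<0$ we have $c|Dq|<|q_t|$. The level sets of $q$ are then spacelike graphs, and $-q$ is a time function. We use it to continue the solution in the domain of determinacy of the above graph, down to the level $q_1$ at most, under the bootstrap bounds
\[
1\le\xi\le4,\qquad |V|\le2,\qquad Y_\pm\le-\tfrac1{12}\vartheta^{-\al}.
\]
Along every characteristic and particle path, $q$ decreases and the elapsed time is at most $12\int_0^\vartheta(\vartheta/q)^\al dq=O(\vartheta)$, since $\al<1$. So $x$ and $\xi$ change by $O(\vartheta)$, and by \eqref{E:V} so does $V$. Since $\beta$ is near $-1$, we have $S<0$, and \eqref{E:Lax} gives
\[
\pa_\mp Y_\pm\le C|Y_\pm|+Cq^{-\al}|\pa_\mp q|.
\]
Hence $Y_\pm\le-\frac16\vartheta^{-\al}(1-O(\vartheta))$. All the bootstrap bounds are improved.

Suppose that $B_\pm$ stay bounded. Then the solution reaches the level $q_1$, on a graph $\tau=\frac73a^2+O(\vartheta)$ over $1+O(\vartheta)\le a\le2-O(\vartheta)$. Along this graph $\tau$ changes by $7+O(\vartheta)$. But the graph is spacelike, so $|d\tau/dx|<1/c\le1$ and $\tau$ changes by at most $\log2$. This is a contradiction.

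Thus $B_++B_-$ becomes unbounded below while $q_1\le q\le\vartheta$. Since $\pa_ru=-V+(B_++B_-)/(2q)$, a shock forms.
\end{proof}

The next lemma identifies the first singularity and makes its time stable.

\begin{lemma}\label{L:First}
Let $\xi$ be a smooth solution on $[t_0,t_1)\times[a_1,a_2]$, where $a_1>0$, $t_1-t_0$ is bounded and $\ka$ is close to $1$ in $C^2$. Suppose that on the base and the sides, $(\xi,V,\beta,B_\pm)$ lies in a fixed compact subset of $\{\xi>0,\ q>0\}$. Then $\xi^{\pm1}$, $q^{\pm1}$ and $V$ are uniformly bounded, and
\[
-\frac C{t_1-t}\le B_\pm\le C.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Amplitudes.} The radius increases with $a$, so $r$ and $\xi$ are bounded above and below. We use Riemann invariants weighted by a power of $r$, as in \cite{Tsuge}. Let $c_s=rcq$ be the sound speed, $K=P\varrho^{-\ga}$ and $R_\pm=\frac2{\ga-1}c_s\pm u$. Then
\[
\pa_\pm R_\pm=-\frac{2uc_s}r\mp\frac M{r^2}+\frac{c_s}{\ga(\ga-1)}\pa_\pm\log K,\qquad \pm\pa_\pm\log K=cn>0.
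\]
With $l=\frac{2(\ga-1)}{\ga+1}$ and $\pa_-r=u-c_s$, this gives
\[
\pa_-(r^lR_-)\le-lr^{l-1}\Big(u^2+\frac2{\ga-1}c_s^2\Big)+r^{l-2}M\le C.
\]
Hence $R_-\le C'$. Wherever $R_+>C'$ we have $u>0$, and so $\pa_+(R_+/K)\le0$. Thus $R_+$ is bounded above too. Since $R_++R_-\ge0$, both $u$ and $c_s$ are bounded, and therefore so are $V$, $cq$ and $1/q$.

\emph{Step 2: Gradients.} Now $H_\pm=O(1)$, $S=O(q)$, $\pa_\mp V=\pm c\,\pa_\mp q+O(1)$ and $\pa_\mp(cq^{2\al})=O(1)$. Put $k_1=\frac{5-3\ga}{3-\ga}$ and
\[
g_\pm=k_1Vq^{1-\al}\mp cq^{2\al}\int_1^q\Big(\frac{3n+9\ga-3}4+\Big(k_1-\frac{9\ga-7}4\Big)s\Big)s^{-3\al}\,ds.
\]
Then $g_\pm=O(q^{1-\al})$, and $\pa_\mp g_\pm$ equals the last term of \eqref{E:Lax} up to $O(q^{1-\al})$. So $\tilde Y_\pm=Y_\pm-g_\pm$ satisfies
\[
\pa_\mp\tilde Y_\pm=-\al q^{\al-1}Y_\pm^2+O\big(|\tilde Y_\pm|+q^{1-\al}\big),\qquad \pa_tq^{1-\al}=\tfrac{1-\al}2(Y_++Y_-).
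\]
Gronwall's inequality bounds $\max\{\tilde Y_+,\tilde Y_-,q^{1-\al}\}$ from above. It follows that $\pa_\mp\tilde Y_\pm\le-C^{-1}\tilde Y_\pm^2$ wherever $\tilde Y_\pm$ is sufficiently negative. The characteristic issuing from such a point cannot reach the sides, where $\tilde Y_\pm$ is bounded. Along it $\tilde Y_\pm$ blows up within time $C/|\tilde Y_\pm|$, which must therefore be at least $t_1-t$.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{T:Connect}]
Existence follows from Lemma \ref{L:Series} and Theorem \ref{T:Global}. For $d>0$, the pair $(k_b,d_b)$ tends to $(0,1)$ as $b\to0$ and to $(1,0)$ as $b\to\infty$. On the shell $a=1$ the models depend continuously on their parameters with respect to $\dist$, uniformly in $\tau\ge0$. This follows from Lemma \ref{L:Cauchy}(i) for bounded $\tau$ and from Lemma \ref{L:Series} for large $\tau$. Undoing the scaling gives the limits as $a\to0$ and as $a\to\infty$. The remaining case, $\tau\to\infty$ with $a$ bounded, follows from Lemma \ref{L:Series}.
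\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
Part (i) follows from Theorem \ref{T:Local}, Proposition \ref{P:Outer} and Theorem \ref{T:Connect}. The final densities are read off from $\Xi_{0,d}(0,a)=d^{2/3}a^{4/3}$ and from $\Xi_{1,0}(0,a)=\Xi_{1,0}(0,1)\,a^{2/m}$, which holds by self-similarity. If $d<0$, then $k_b\to0$ and $\tau_b\sim|d|b^2$ as $b\to0$. So Proposition \ref{P:Shock} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Scaling}]
The constants in \eqref{E:Conv} are locally uniform in the datum. By Lemma \ref{L:Cauchy}(i) and the compactness of $\mathcal K$, the function $\log\varrho_+$ is Lipschitz in $\log r$. Hence \eqref{E:Conv} at $\tau=0$ and \eqref{E:Star} give (i). The radius of the core is of order $a_*\tau_*^{2/3}$ and its mass is of order $a_*^3$.

For (ii), rescale by $(\tau_*,a_*)$ and let $d\to0^-$. Then $\ka\to1$, and the model becomes $\Xi_{1,-1}$. The rescaled solutions are smooth in two regions:
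\[
\{a^2(\tau^{-2\mu}+\tau^{-1})\le\eta\}\qquad\text{and}\qquad\{a_2/2\le a\le a_0/a_*,\ \tau\ge0\},
\]
for a fixed large $a_2$. There their vectors $(\xi,V,\beta,B_\pm)$ converge locally uniformly to that of $\Xi_{1,-1}$. These facts follow from Theorem \ref{T:Local}, Proposition \ref{P:Outer} and Lemma \ref{L:Cauchy}(ii). By Proposition \ref{P:Shock}, with $b$ a small fixed multiple of $a_*$, the solutions become singular at some $\tau\ge2\tau_3$, where $\tau_3>0$ is fixed.

Choose $a_1$ small and $\tau_2$ large so that the base and the left side of the rectangle $\{\tau_3\le\tau\le\tau_2,\ a_1\le a\le a_2\}$ lie in the first region. The first singularity then occurs inside this rectangle. By Lemma \ref{L:First} and the continuation criterion it is a shock. In the original variables it encloses a mass $\asymp a_*^3$.

All of this applies to $\Xi_{1,-1}$ itself, which is the rescaled solution for the datum $\Xi_{1,d}|_{\tau=1}$. Let $\tau_-$ be its first singular time, and put $\tau_s=(T-t_s)/\tau_*$. Fix $\tau'>\tau_-$. By \eqref{E:Comp}, for small $|d|$ the rescaled solutions exist on the part $\tau\ge\tau'$ of the rectangle, and their vectors converge there. Hence $\limsup\tau_s\le\tau_-$.

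Suppose that $\tau_s\le\tau_--\varepsilon$ along a sequence, with $\varepsilon>0$. Then Lemma \ref{L:First} gives $|B_\pm|\le C/\varepsilon$ for $\tau>\tau_-$. This bound passes to $\Xi_{1,-1}$, contradicting the definition of $\tau_-$. So $\tau_s\to\tau_-$. The formula for the central density follows from $\xi_0\sim\tau^{2/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Stars}]
We use Makino's variable $\chi=P^{(\ga-1)/(2\ga)}$ \cite{Makino}. With $K=P\varrho^{-\ga}$ and $D_t=\pa_t+u\pa_r$, the radial equations in $r\ge\frac12$ form the symmetrisable hyperbolic system
\[
D_t\chi+\tfrac{\ga-1}2\chi\big(u_r+\tfrac2ru\big)=0,\qquad D_tu+\tfrac{2\ga}{\ga-1}K^{1/\ga}\chi\chi_r+\frac M{r^2}=0,\qquad D_tK=D_tM=0.
\]
The relation $M_r=4\pi r^2\varrho$ is preserved, because $\varrho=(P/K)^{1/\ga}$ and $M_r/(4\pi r^2)$ both satisfy the continuity equation.

Take $\Xi_{1,0}$ at a time $\tau=\tau_0\le1$. Multiply $\chi$ and $u$ by a cutoff which equals $1$ for $r\le1$, vanishes for $r\ge2$, and has all its positive powers smooth. Keep $K$ on $r\le2$, extend it to a positive function which is constant for $r\ge3$, and recompute $M$. By Theorem \ref{T:Global}, these data are bounded in every $C^l(\{r\ge\frac12\})$ uniformly in $\tau_0$, with $K$ bounded below. Their lifespan is therefore bounded below.

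For small $\tau_0$ the exterior solution thus exists beyond $\tau=0$. By finite speed of propagation it coincides with $\Xi_{1,0}$ near $r=\frac34$ for $0\le\tau\le\tau_0$. Gluing the two gives a compactly supported solution whose only singular point up to time $T$ is $(T,0)$.

By Theorem \ref{T:Global}, the backward characteristics from $\{a\ge a_0,\ t\le T\}$ stay a positive distance from the centre. Continuous dependence for the system above shows that small perturbations remain smooth in this region. Theorems \ref{T:Main} and \ref{T:Scaling} describe the rest of the star, and such perturbations can give $d$ either sign.
\end{proof}

\end{document}
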